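\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\St}{{\mathcal S}}

\begin{document}
\title{Quasirandomness in bounded degree\\ and the Laplacian modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A dense graph is quasi-random when it has only those vertex partitions that no graph can avoid. We show that the corresponding notion for local-global limits of $d$-regular graphs is empty when $d$ is large. Random $d$-regular graphs have colorings that cannot be approximated on certain $d$-regular graphs of large girth. Moreover, no sequence of $d$-regular graphs has only the colorings common to all graphs of large girth. The obstruction comes from the Laplacian modulo a prime. For every prime $p$ and every large $d$, we construct $d$-regular graphs of logarithmic girth, with nontrivial eigenvalues $O(\sqrt d\log d)$, whose adjacency matrix (or Laplacian) has a kernel of linear dimension over $\F_p$.
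\end{abstract}
\setlength{\parskip}{8pt}

\section{Introduction}

The theory of quasi-random graphs \cite{CGW} singles out the graphs with the least possible structure. In such a graph, the edges between the classes of any vertex partition are distributed as they would be for a random partition. Since every graph can be partitioned at random, a quasi-random graph has only the partitions that are unavoidable. Chung \cite{Chung} carried this picture over to sparse graphs by means of the normalized Laplacian. In her theory the quasi-random sequences are those converging to a graphlet of rank $1$. For unweighted regular graphs, this requires the degrees to tend to infinity.

For a fixed degree $d$, the natural candidates are the graphs of large girth, which converge locally to the $d$-regular tree \cite{BS}. Their partitions are compared through the neighborhood statistics of vertex colorings, following Bollob\'as and Riordan \cite{BR} and Hatami, Lov\'asz and Szegedy \cite{HLS}. It was conjectured in \cite{HLS} that every coloring of a random regular graph can be imitated by a local algorithm, and hence on every regular graph of large girth. Gamarnik and Sudan \cite{GS} disproved the statement about local algorithms for large $d$ (see also \cite{RV}). Their result leaves two basic questions. Does every coloring of a random regular graph nevertheless have a counterpart on every regular graph of large girth? If not, is there some other graph sequence whose colorings are all unavoidable?

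We answer both questions in the negative for all large $d$. The colorings involved are the solutions of
\[
Lx={\mathbf 0} \qquad\mbox{and}\qquad Lx={\mathbf 1} \pmod p,
\]
where $L=dI-A$ is the combinatorial Laplacian. By linear algebra, a graph either has many solutions of the first equation or has an approximate solution of the second. Random regular graphs fail the first alternative. Our main task is to construct regular graphs of large girth which fail the second.

Such graphs must have a kernel of linear dimension modulo $p$. This cannot happen over the reals, because the limiting spectral distribution has no atoms \cite{McKay}. Nor does it happen for random regular graphs \cite{Huang,Meszaros}. The behavior of normalized ranks modulo $p$ under local convergence has been studied since the work of Farber \cite{Farber}; see \cite{BLLS,Jaikin,Luck}. That literature allows arbitrary matrices over a group ring, whose nonzero entries may form many short cycles. We need the most restricted case, in which the matrix is the adjacency matrix or the Laplacian itself and the local limit is a tree.

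Section \ref{def} contains the definitions and the two main theorems. In Section \ref{code} we prepare an auxiliary code on the edges of a graph of large girth. In Section \ref{hyp} we multiply its codewords on a high power of the graph. This gives so many parity checks that we can select an overdetermined family of them without short cycles. Section \ref{reg} converts this family into a regular graph. In Section \ref{rand} we compare these graphs with random ones and answer the two questions above. Some open problems are collected in Section \ref{remarks}.

Several of our tools come from earlier work. The graphs in Section \ref{code} are quaternionic graphs of the kind introduced by Morgenstern \cite{Morg}, written with skew polynomials as in \cite{CS,RSV}. The code is a Tanner code \cite{Tanner}. Tanner codes with low-rate polynomial constraints, and their products, are studied in \cite{DLZ,GTZ,KT}. Our way of finding codewords was suggested by the action of Hecke operators on modular forms of different weights modulo $p$ \cite{BDJ}, although no result of that theory is used. The zero-sum argument in Section \ref{hyp} follows \cite{AFK}, and the entropy inequality in Section \ref{rand} is from \cite{BSz}.

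\section{Star distributions and the Laplacian modulo $p$}\label{def}

All graphs are finite and simple. In a graph sequence $\bG=(G_1,G_2,\ldots)$, all graphs are $d$-regular for a fixed $d\geq 3$, and the number of vertices tends to infinity. The sequence has {\it large girth} if the girth of $G_j$ tends to infinity. The {\it nontrivial eigenvalues} of a graph are the real eigenvalues of its adjacency matrix $A$, with one copy of $d$ removed.

\subsection{Star distributions}

Let $x:V(G)\rightarrow\Sigma$ be a coloring by a finite set $\Sigma$. Choose a vertex $v_0$ uniformly at random and list its neighbors $v_1,\ldots,v_d$ in random order. The {\it star distribution} of $x$ is the law of
\[
(X_0,X_1,\ldots,X_d)=\big(x(v_0),x(v_1),\ldots,x(v_d)\big).
\]
The variables $X_1,\ldots,X_d$ are exchangeable, and all the $X_i$ have the same law.

For a graph sequence $\bG$, let $\St(\bG)$ be the set of all limits of star distributions of colorings along subsequences of $\bG$, over all finite sets $\Sigma$. We call $\bG$ {\it strongly quasi-random} if
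\[
\St(\bG)\subseteq \St(\bH)\quad\mbox{for every $d$-regular sequence $\bH$ of large girth.}
\]

\begin{remark}{\rm
Local-global convergence \cite{HLS} uses colored balls of every radius. We use only radius $1$, and we allow subsequences of $\bH$. Both choices make the condition easier to satisfy, so our nonexistence theorem also applies to the stricter versions of the definition.}
\end{remark}

\subsection{The main theorems}

For a prime $p$ and a function $x:V(G)\rightarrow\F_p$, we write
\[
Lx(v)=d\,x(v)-\sum_{u\sim v}x(u).
\]
The proportion of vertices at which $Lx$ takes a given value is determined by the star distribution of $x$.

\begin{theorem}\label{main1}
For every sufficiently large $d$, there are two $d$-regular sequences $\bR$ and $\bY$ of large girth, with nontrivial eigenvalues $O(\sqrt d\log d)$, such that no $d$-regular sequence $\bG$ satisfies
\[
\St(\bG)\subseteq\St(\bR)\cap\St(\bY).
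\]
In particular, there is no strongly quasi-random sequence of degree $d$.

Furthermore, with probability tending to $1$, a uniformly random $d$-regular graph on $n$ vertices has a function $x:V\rightarrow \F_3$ with $Lx=1$ at all but $o(n)$ vertices. On the graphs of $\bY$, every function violates this equation on a proportion at least $c(d)>0$ of the vertices.
\end{theorem}

The sequence $\bY$ is supplied by the following theorem.

\begin{theorem}\label{main2}
For every prime $p$ there are constants $d_0$ and $C$ with the following property. For every $d\geq d_0$ and $\lambda\in\F_p$, there is $c>0$ such that, for infinitely many $n$, some $d$-regular graph $G$ on $n$ vertices satisfies:
\begin{description}
\item[(i)] The girth of $G$ is at least $c\log n$.
\item[(ii)] The nontrivial eigenvalues of $G$ have absolute value at most $C\sqrt d\log d$.
\item[(iii)] The kernel of $A-\lambda I$ over $\F_p$ has dimension at least $cn$.
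\end{description}
If $\lambda\equiv d \pmod p$, and either $p$ is odd or $d$ is even, then we can also require:
\begin{description}
\item[(iv)] Every $x:V(G)\rightarrow\F_p$ has $Lx(v)\neq 1$ for at least $cn$ vertices $v$.
\end{description}
\end{theorem}

\begin{remark}{\rm
For $p=2$ and $d$ even, (iv) says that for every vertex set $S$, at least $cn$ vertices have an even number of neighbors in $S$. The case of $p=2$ and $d$ odd has to be excluded, since $(A+I)x={\mathbf 1}$ is solvable modulo $2$ on every graph \cite{Sutner}.}
\end{remark}

\begin{remark}{\rm
By (ii), these graphs have the discrepancy property $P(\epsilon)$ of \cite{Chung} with $\epsilon=O(\log d/\sqrt d)$. For $\lambda\equiv d$, (iii) says that the sandpile group of $G$ has $p$-rank at least $cn-1$. For random regular graphs this $p$-rank is bounded in probability \cite{Meszaros}.}
\end{remark}

\section{A code on the edges of a graph of large girth}\label{code}

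Let $q$ be a power of $p$, and put $Q=q^2$ and $\K=\F_{Q^2}$. For $z\in\K$ we write $\bar z=z^Q$ and $N(z)=z\bar z\in\F_Q$. The group
\[
U=\{\xi\in\K : N(\xi)=1\}
\]
is cyclic of order $Q+1$. The map $z\mapsto z/\bar z$ sends $\K^*$ onto $U$ with kernel $\F_Q^*$. Hence the sets
\[
\Lambda_\xi=\{z\in\K : z=\xi\bar z\},\qquad \xi\in U,
\]
are the $Q+1$ distinct one-dimensional $\F_Q$-subspaces of $\K$.

\subsection{The graph}

Let $\K\{\tau\}$ be the ring of polynomials in $\tau$ with the rule $\tau a=\bar a\tau$ for $a\in\K$. The element $\tau^2$ is central. For $a\in \K$ we put $s_a=1+a\tau$, so that
\begin{equation}\label{prod}
s_as_b=1+(a+b)\tau+a\bar b\,\tau^2 .
\end{equation}
Fix an integer $g\geq 2$. The polynomials with constant term $1$, taken modulo $\tau^{g+1}$, form a $p$-group $P$ of order $Q^{2g}$.

Let $\Gamma$ be the bipartite graph whose left and right sides are copies of $P$ and whose edge set is $E=P\times U$. The edge $(h,\xi)$ has {\it label} $\xi$, and it joins the left vertex $h$ to the right vertex $hs_\xi$. Each vertex meets exactly one edge of each label.

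\begin{lemma}\label{girth}
The girth of $\Gamma$ is greater than $g$. The automorphisms of $\Gamma$ which preserve the two sides and multiply all labels by a common factor act transitively on $E$.
\end{lemma}

\begin{proof}
A cycle of length $2m\leq g$ gives a relation $s_{\xi_1}s_{\xi_2}^{-1}\cdots s_{\xi_{2m-1}}s_{\xi_{2m}}^{-1}=1$ in $P$, with $\xi_i\neq\xi_{i+1}$. Since $s_\xi s_{-\xi}=1-\tau^2$ for $\xi\in U$, we obtain
\begin{equation}\label{rel}
s_{\xi_1}s_{-\xi_2}\cdots s_{\xi_{2m-1}}s_{-\xi_{2m}}=(1-\tau^2)^m .
\end{equation}
This holds in $\K\{\tau\}$ itself, because both sides have degree at most $g$.

Let $\K\{\tau\}$ act $\F_Q$-linearly on $\K$, with $\tau$ acting as $z\mapsto\bar z$. The right side of (\ref{rel}) acts as zero. For $\xi\in U$, the map $s_\xi$ has kernel $\Lambda_{-\xi}$ and image $\Lambda_\xi$. Since $\xi_i\neq\xi_{i+1}$, the image of each factor in (\ref{rel}) differs from the kernel of the factor on its left. So the left side does not act as zero, which is a contradiction.

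Left multiplication by an element of $P$ is an automorphism of $\Gamma$ preserving labels. Conjugation by $a\in\K^*$ is an automorphism multiplying every label by $a/\bar a$. Together these act transitively on $E$.
\end{proof}

\subsection{The code}

We use two spaces of functions from $U$ to $\K$:
\[
C={\rm span}\{\xi^i : |i|\leq q-1\},\qquad
C'=\{f^q : f\in C\}={\rm span}\{\xi^{qi} : |i|\leq q-1\}.
\]
A function $x:E\rightarrow\K$ induces at each vertex a function on $U$, by means of the labels. Let $\mathcal C$ be the space of those $x$ which induce a member of $C$ at every left vertex and a member of $C'$ at every right vertex.

\begin{lemma}\label{dim}
The space $\mathcal C$ has dimension at least $|P|=|E|/(Q+1)$.
\end{lemma}

\begin{proof}
Throughout the proof, $\eta$ and $\rho$ range over the elements of $\K\setminus U$. For $\xi\in U$ we put $z=\xi+\eta\neq 0$ and define
\[
\theta(\xi,\eta)=\bar\xi\, z/\bar z\in U,\qquad
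\omega(\xi,\eta)=\left(\frac{N(z)}{1-N(\eta)}\right)^{q-1}.
\]
Define operators $B_\eta$ on $\K^U$ and $T$ on $\K^E$ by
\begin{align*}
B_\eta f(\xi)&=\omega(\xi,\eta)f\big(\theta(\xi,\eta)\big),\\
Tx(h,\xi)&=\sum_\eta\omega(\xi,\eta)\,x\big(hs_\eta^{-1},\theta(\xi,\eta)\big).
\end{align*}
Let $R_\eta$ denote the translation $R_\eta f(h)=f(hs_\eta^{-1})$ on $\K^P$. Then
\begin{equation}\label{left}
T=\sum_\eta R_\eta\otimes B_\eta .
\end{equation}

\noindent
{\it Claim 1:} Each $B_\eta$ maps $C$ into $C$.

For $f(\xi)=\xi^i$ with $|i|\leq q-1$, the function $B_\eta f$ is a constant multiple of
\[
\xi^{-i}(\xi+\eta)^{q-1+i}(\xi^{-1}+\bar\eta)^{q-1-i}.
\]
All exponents of $\xi$ in this expression lie between $-(q-1)$ and $q-1$.

\noindent
{\it Claim 2:} We have $\sum_\eta B_\eta=-J$, where $J$ is the all $1$'s matrix.

Fix $\xi,\xi'\in U$ and a nonzero $z_0\in\Lambda_{\xi\xi'}$. We have $\theta(\xi,\eta)=\xi'$ exactly when $z=tz_0$ for some $t\in\F_Q^*$. We can write $\omega(\xi,\eta)=N(z)^{q-1}(1-N(\eta))^{Q-q}$, and this expression vanishes at the excluded values $\eta\in U$. With $b=z_0\bar\xi+\bar z_0\xi$, the $(\xi,\xi')$ entry of $\sum_\eta B_\eta$ is therefore
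\[
\sum_{t\in\F_Q^*}\big(t^2N(z_0)\big)^{q-1}\big(tb-t^2N(z_0)\big)^{Q-q}.
\]
The exponents of $t$ lie between $Q+q-2$ and $2Q-2$, and only the last of these is divisible by $Q-1$. Its coefficient is $N(z_0)^{Q-1}=1$, since $Q-q$ is even. Hence the sum is $-1$.

Next we describe $T$ from the right side of $\Gamma$. We identify $\K^E$ with $\K^P\otimes\K^U$ in a second way, indexing each edge by its right endpoint and its label.

\noindent
{\it Claim 3:} In these coordinates $T=\sum_\rho R_\rho\otimes B'_\rho$, where each $B'_\rho$ maps $C'$ into $C'$ and $\sum_\rho B'_\rho=-J$.

Given $\xi$ and $\eta$, put $\theta=\theta(\xi,\eta)$ and $\rho=\bar\eta z/\bar z$. Then $N(\rho)=N(\eta)$, $\theta+\rho=\eta+\xi$ and $\theta\bar\rho=\eta\bar\xi$. By (\ref{prod}),
\[
s_\theta s_\rho=s_\eta s_\xi .
\]
So if $(h,\xi)$ has right endpoint $h'$, then $(hs_\eta^{-1},\theta)$ has right endpoint $h's_\rho^{-1}$. Also, $u=\xi-\rho$ satisfies
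\[
u\bar z=1-N(\rho).
\]
Thus $\xi$ and $\rho$ determine $z$, and for fixed $\xi$ the map $\eta\mapsto\rho$ is a permutation of $\K\setminus U$. The same identity gives
\[
\frac z{\bar z}=\frac u{\bar u},\qquad
\frac{N(z)}{1-N(\eta)}=\left(\frac{N(u)}{1-N(\rho)}\right)^{-1}.
\]
Since $y^{-(q-1)}=y^{q(q-1)}$ for $y\in\F_Q^*$, we conclude that
\[
\theta(\xi,\eta)=\theta(\xi,-\rho),\qquad \omega(\xi,\eta)=\omega(\xi,-\rho)^q .
\]
Hence $T$ has the stated form, with $B'_\rho f(\xi)=\omega(\xi,-\rho)^qf(\theta(\xi,-\rho))$. Each row of $\sum B'_\rho$ is a reindexing of the sum for the same row of $\sum B_\eta$, so $\sum B'_\rho=-J$. Finally $B'_\rho(f^q)=(B_{-\rho}f)^q$, and Claim 1 shows that $C'$ is preserved. This proves Claim 3.

The right translations of $\K^P$ form a $p$-group, so in a suitable basis they are all upper triangular with $1$'s on the diagonal. By (\ref{left}) and Claim 2, $T$ is then block triangular with $|P|$ diagonal blocks equal to $-J$. Since $|U|=1$ in $\K$, the matrix $J$ is a projection onto the constant functions. Therefore the generalized eigenspace $W$ of $T$ for the eigenvalue $-1$ has dimension $|P|$.

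By Claim 1, $T$ acts on the quotient $\K^P\otimes(\K^U/C)$. The diagonal blocks of this action vanish, because $C$ contains the constants. So $T$ is nilpotent on the quotient, and $W\subseteq\K^P\otimes C$. In other words, $W$ satisfies the constraints at the left vertices. By Claim 3, the same argument applies at the right vertices. Hence $W\subseteq\mathcal C$.
\end{proof}

\section{Hypergraphs of large girth with many zero-sum functions}\label{hyp}

The constraints defining $\mathcal C$ are dense at each vertex, and so they contain many short cycles. We now produce constraints which are plain sums and have no short cycles at all.

A hypergraph consists of {\it points} and {\it blocks}. A {\it cycle} of length $\ell\geq2$ consists of distinct points $v_1,\ldots,v_\ell$ and distinct blocks $B_1,\ldots,B_\ell$ with $v_i,v_{i+1}\in B_i$, where $v_{\ell+1}=v_1$. For a hypergraph $\mathcal H$, let $Z(\mathcal H)$ be the space of $\F_p$-valued functions on the points whose sum over every block is zero.

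\begin{theorem}\label{hyper}
Let $M\geq p$ be a power of $p$. There are an integer $w$ with $3\leq w=O_p(\log^2M)$ and constants $D,\gamma>0$ with the following property. For every $g\geq 2$ there is a $w$-uniform hypergraph $\mathcal H$ on a nonempty set $S$, with $|S|\leq e^{Dg}$, such that:
\begin{description}
\item[(a)] $\mathcal H$ has no cycle of length at most $g$.
\item[(b)] Every degree is a positive multiple of $M$ and is at most $D$.
\item[(c)] $\dim Z(\mathcal H)\geq\gamma|S|$.
\end{description}
\end{theorem}

\begin{proof}
Put $\kappa=(1+2\sqrt2)/4<1$. Let $q$ be the least power of $p$ for which $r=\lfloor q/4\rfloor$ satisfies
\begin{equation}\label{choice}
(q^2+1)^2(M+1)\,\kappa^r\leq 1/2 .
\end{equation}
Then $q=O_p(\log M)$. We use the notation of Section \ref{code}. Let $U_0$ be the largest subgroup of $U$ of odd order, and put $w=|U_0|$. Thus $w=q^2+1$ if $q$ is even, and $w=(q^2+1)/2$ if $q$ is odd.

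For $\zeta\in U_0$ we define two permutations of $E$. The permutation $\alpha_\zeta$ keeps the left endpoint of an edge and multiplies its label by $\zeta$. The permutation $\beta_\zeta$ keeps the right endpoint and multiplies the label by $\zeta^q$. Together with their inverses, these give four free actions $\alpha,\alpha^{-1},\beta,\beta^{-1}$ of $U_0$ on $E$.

Let $\Omega=U_0\times E^r$. A {\it type} is a sequence $(\sigma^{(1)},\ldots,\sigma^{(r)})$ in which each entry is one of the four actions. It determines a free action of $U_0$ on $\Omega$,
\[
\zeta\cdot(a,e_1,\ldots,e_r)=\big(\zeta a,\ \sigma^{(1)}_\zeta e_1,\ \ldots,\ \sigma^{(r)}_\zeta e_r\big).
\]
Let $\mathcal B$ be the hypergraph on $\Omega$ whose blocks are the orbits of all these actions. Orbits of different types count as different blocks. Then $\mathcal B$ is $w$-uniform and every point has degree $4^r$. Put $\gamma=w^{-1}(Q+1)^{-r}$.

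\noindent
{\it Claim 1:} For every $S\subseteq\Omega$, the restriction of $Z(\mathcal B)$ to $S$ has dimension at least $\gamma|S|$.

Let $x\in\mathcal C$ and $e\in E$, and let $\sigma$ be one of the four actions. Then $\zeta\mapsto x(\sigma_\zeta e)$ is a linear combination of the powers $\zeta^i$ with $|i|\leq q-1$. For $\beta^{\pm1}$ this uses $\zeta^{q^2}=\zeta^{-1}$. For $x_1,\ldots,x_r\in\mathcal C$, consider
\[
F(a,e_1,\ldots,e_r)=a^{r(q-1)+1}\,x_1(e_1)\cdots x_r(e_r).
\]
Along any block, $F$ is a linear combination of the powers $\zeta^i$ with
\[
1\leq i\leq 2r(q-1)+1<(q^2+1)/2\leq w .
\]
Each of these has sum zero over $U_0$. By Lemma \ref{dim}, the functions $F$ span a space of dimension at least $|P|^r=\gamma|\Omega|$ over $\K$. The rank of the incidence matrix of $\mathcal B$ is the same over $\K$ and over $\F_p$. Hence $\dim Z(\mathcal B)\geq\gamma|\Omega|$.

Choose a set $I$ of at least $\gamma|\Omega|$ points on which the members of $Z(\mathcal B)$ take arbitrary prescribed values. The automorphisms in Lemma \ref{girth} commute with $\alpha_\zeta$ and $\beta_\zeta$. Applying them in each coordinate, together with the translations of $U_0$, we get a transitive group of automorphisms of $\mathcal B$. By averaging, some image of $I$ under this group contains at least $\gamma|S|$ points of $S$. This proves Claim 1.

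\noindent
{\it Claim 2:} For $2\leq\ell\leq g$, the number of cycles of length $\ell$ in $\mathcal B$ is at most $|\Omega|\,w^\ell(4\kappa)^{r\ell}$.

A cycle is determined by its first point, by the types of its $\ell$ blocks, and by elements $\zeta_1,\ldots,\zeta_\ell\in U_0\setminus\{1\}$ which carry each point to the next. Fix the first point and the $\zeta_i$, and choose the types independently and uniformly at random. The $r$ coordinates in $E$ then move independently. It suffices to show that each one returns to its starting edge with probability at most $\kappa^\ell$.

The actions $\alpha$ and $\beta$ define an action of the free product $U_0*U_0$ on $E$. A reduced word is an alternating product of nontrivial elements of the two factors, and its length is the number of these elements. Under the successive letters of such a word, an edge traces a non-backtracking walk. By Lemma \ref{girth}, a nonempty reduced word of length at most $g$ fixes no edge. So a coordinate returns only if its random word reduces to the empty word.

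At each step, at least two of the four choices increase the reduced length by $1$. At most one choice decreases it, and then by $1$, because $\zeta_i\neq\zeta_i^{-1}$ in a group of odd order. With $t=1/\sqrt2$, each step therefore multiplies the expectation of $t^{\,\rm length}$ by at most
\[
\frac{2t+1+t^{-1}}4=\kappa .
\]
Hence the length is $0$ after $\ell$ steps with probability at most $\kappa^\ell$. This proves Claim 2.

Now keep each block of $\mathcal B$ independently with probability $w(M+1)4^{-r}$, which is at most $1$ by (\ref{choice}). The expected number of blocks kept is $(M+1)|\Omega|$. By Claim 2 and (\ref{choice}), the expected number of cycles of length at most $g$ among them is at most
\[
|\Omega|\sum_{\ell\geq2}\big(w^2(M+1)\kappa^r\big)^\ell\leq|\Omega| .
\]
Delete one block from each such cycle. For some outcome, at least $M|\Omega|$ blocks remain.

Since $M$ is a prime power, Olson's theorem \cite{Olson} states that every sequence of more than $(M-1)m$ elements of $({\mathbb Z}/M{\mathbb Z})^m$ has a nonempty subsequence with sum zero. We apply it to the incidence vectors of the remaining blocks. This gives a nonempty family $\mathcal H$ in which all degrees are divisible by $M$. Let $S$ be the union of its blocks.

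Then (a) holds, and (c) follows from Claim 1. The degrees are at most $4^r$, and $|S|\leq w(Q+1)^rQ^{2gr}$. So the remaining assertions hold for a suitable $D$.
\end{proof}

\section{Regular graphs with large eigenspaces modulo $p$}\label{reg}

We will replace each point of $\mathcal H$ by a finite tree carrying an eigenvector. Throughout this section, $\lambda\in\F_p$ is fixed and $d$ is sufficiently large in terms of $p$.

\subsection{Trees carrying an eigenvector}

A {\it $\lambda$-tree} is a finite tree of maximum degree at most $d$, together with an $\F_p$-valued function $\varphi$ on its vertices such that $A\varphi=\lambda\varphi$. A vertex $u$ with $\varphi(u)\neq0$ is said to have $d-\deg(u)$ {\it slots}, each of {\it value} $\varphi(u)$. The $\lambda$-tree is {\it normal} if all of its slots have value $1$. Its {\it total} is $\sum_u\varphi(u)$.

\begin{lemma}\label{trees}
For every multiple $t$ of $p$ with $t\geq d^{3p^2}$, there is a normal $\lambda$-tree with exactly $t$ slots. If $\lambda\equiv d$, and either $p$ is odd or $d$ is even, then there are two such trees with different totals.
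\end{lemma}

\begin{proof}
We first find a $\lambda$-tree $Y$ with one distinguished slot, such that all other slots have value $1$ and their number $m$ satisfies $2\leq m\leq d^{p^2}$. Define elements of $\F_p$ by
\[
y_0=0,\qquad y_1=1,\qquad y_{i+1}=\lambda y_i-(d-1)y_{i-1}.
\]
Consider the complete $(d-1)$-ary rooted tree with $h$ levels, numbered $1,\ldots,h$ from the leaves to the root. Give level $i$ the value $y_i$. The eigenvalue equation holds below the root, and it holds at the root if $y_{h+1}=0$. There are three cases.
\begin{itemize}
\item If $\lambda=0$, take $h=1$ and distinguish any slot.
\item If $\lambda\neq0$ and $d\not\equiv1$, the recurrence is invertible. So the sequence is purely periodic, with period less than $p^2$. Take the least $h\geq1$ with $y_{h+1}=0$, and distinguish the slot at the root.
\item If $\lambda\neq0$ and $d\equiv1$, then $y_i=\lambda^{i-1}$ for $i\geq 1$. Take $h=p$, so that the root has value $1$ and its children have value $\lambda^{-1}$. Keep only $j$ of the branches at the root, where $1\leq j<p$ and $j\equiv\lambda^2$. The result is a normal $\lambda$-tree, and we distinguish any slot.
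\end{itemize}
Let $y\neq0$ be the value of the distinguished slot, and let $s$ be the total of $Y$.

A slot of value $a$ in any $\lambda$-tree can be {\it closed} as follows. Choose $j$ with $1\leq j<2p$ and $a+jy=0$. Add a new vertex of value $0$, and join it to the given slot and to the distinguished slots of $j$ new copies of $Y$. We obtain a $\lambda$-tree in which the given slot is replaced by $jm$ slots of value $1$. The total increases by $js$.

Let $j_0$ satisfy $1\leq j_0<p$ and $1+j_0y=0$. A slot of value $1$ can be closed with $j=j_0$ or with $j=j_0+p$. These two operations increase the number of slots by
\[
k_1=j_0m-1\qquad\mbox{and}\qquad k_2=k_1+pm,
\]
and each adds $j_0s$ to the total. Since $k_1$ is prime to $m$, the number $\gcd(k_1,k_2)$ divides $p$. So every multiple of $p$ which is at least $2k_1k_2$ can be written as
\begin{equation}\label{rep}
a_1k_1+a_2k_2\qquad\mbox{with integers $a_1\geq0$ and $a_2\geq k_1$.}
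\end{equation}
Note that $2k_1k_2\leq 8p^2d^{2p^2}$.

Start with a vertex of value $0$ joined to the distinguished slots of $p$ copies of $Y$. This is a normal $\lambda$-tree with $pm$ slots and total $0$. Write $t-pm$ in the form (\ref{rep}) and perform the two operations $a_1$ and $a_2$ times. We obtain a normal $\lambda$-tree with $t$ slots and total $(a_1+a_2)j_0s$. This proves the first assertion.

Now suppose $\lambda\equiv d$. Summing the eigenvalue equation gives $\sum_u(d-\deg u)\varphi(u)=0$. Thus the number of slots of every normal $\lambda$-tree is divisible by $p$. In particular, $p$ divides $k_1$ and $k_2$, and so $p$ does not divide $m$.

If $s\neq0$, replace $(a_1,a_2)$ by $(a_1+k_2/p,\ a_2-k_1/p)$. The number of slots is unchanged, and the total increases by $mj_0s\neq0$.

If $s=0$, the tree found above has total $0$. To find another, we start from one of the following $\lambda$-trees, each of which has nonzero total.
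\begin{itemize}
\item For $\lambda=0$, take one vertex of value $1$. This covers the case $p=2$.
\item For $\lambda=-1$ and $p$ odd, take two adjacent vertices of value $1$, each with two further neighbors of value $-1$. The total is $-2$.
\item Otherwise, take a star with center of value $\lambda$ and $j$ leaves of value $1$, where $1\leq j<p$ and $j\equiv\lambda^2$. The total is $\lambda(\lambda+1)$.
\end{itemize}
Close each of its slots once. The result is normal, and its number of slots is a positive multiple of $p$ which is $O_p(dm)$. By (\ref{rep}) we can raise this number to $t$. Since $s=0$, none of these operations changes the total.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

Let $M$ be the least power of $p$ which is at least $d^{3p^2}$. For a large $g$, let $\mathcal H$ be the hypergraph on $S$ given by Theorem \ref{hyper}. Its block size satisfies $w=O_p(\log^2d)$, so $w\leq d$. Since all degrees and block sizes are at least $2$, the hypergraph contains a cycle, and hence $|S|>g$.

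For each $v\in S$, choose a normal $\lambda$-tree $(T_v,\varphi_v)$ whose number of slots is the degree of $v$. We take these trees from a fixed finite list, which is possible because the degrees are at most $D$. Match the slots of $T_v$ with the blocks containing $v$. For every block, add a new vertex and join it to its $w$ slots. Call the resulting graph $G^*$.

The graph $G^*$ has maximum degree at most $d$, and every vertex $u\in T_v$ with $\varphi_v(u)\neq0$ has degree exactly $d$. Contracting the trees gives the incidence graph of $\mathcal H$, so the girth of $G^*$ exceeds $g$.

\noindent
{\it Claim 1:} $G^*$ is a subgraph of a $d$-regular graph $G$ which has $n=O_{p,d}(|S|)$ vertices and satisfies (i) and (ii).

Let $G_0$ consist of two disjoint copies of $G^*$, and let $n_0$ be its number of vertices. The sum of the deficiencies $d-\deg(u)$ over $G_0$ is even. We group the missing edge-ends into at most $dn_0/2$ pairs.

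By \cite{Paredes}, for each $d\geq3$ and all large $k$ there is a $d$-regular graph on $\Theta_d(k)$ vertices with girth $\Omega_d(\log k)$ and with nontrivial eigenvalues at most $3\sqrt d$ in absolute value. Take such a graph $H$, disjoint from $G_0$, with at least $4dn_0$ and at most $O_d(n_0)$ vertices. A greedy choice gives a matching of $dn_0$ edges in $H$.

Put $g_0=\lfloor c_0\log n_0\rfloor$, where $c_0=c_0(p,d)>0$ is small. Since $n_0=O_{p,d}(e^{Dg})$, we may assume that $G_0$ and $H$ have girth at least $g_0$, and that $2d^{g_0+1}<dn_0/2$.

We treat the pairs one at a time. Suppose the next pair belongs to the vertices $a$ and $b$, which may coincide. At least $dn_0/2$ edges of the matching are unused, and at most $2d^{g_0+1}$ vertices lie within distance $g_0$ of $\{a,b\}$ in the current graph. So some unused edge $uv$ of the matching is at distance greater than $g_0$ from $\{a,b\}$. Delete $uv$, and add the edges $au$ and $bv$. A new cycle contains an old path from $\{a,b\}$ to $\{u,v\}$, or else an old path from $u$ to $v$ avoiding the edge $uv$. In either case its length is at least $g_0$. At the end we have a $d$-regular graph $G$ satisfying (i).

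The adjacency matrix of $G$ is obtained from that of $H$, padded with zeros, by four changes. We remove a matching, which has norm at most $1$. We add the trees, which have norm at most $2\sqrt d$. We add the edges between slots and blocks, which form a bipartite graph with degrees at most $d$ and $w$ on its two sides, and so have norm at most $\sqrt{dw}$. Finally we add the edges from $G_0$ to $H$, which form disjoint stars and have norm at most $\sqrt d$. By Weyl's inequalities, every nontrivial eigenvalue of $G$ has absolute value at most
\[
\sqrt{dw}+6\sqrt d+1=O_p(\sqrt d\log d).
\]
This proves Claim 1.

For $z\in Z(\mathcal H)$, define $\tilde z:V(G)\rightarrow\F_p$ by
\[
\tilde z(u)=z(v)\varphi_v(u)\quad\mbox{for $u\in T_v$ in the first copy of $G^*$,}
\]
and by $\tilde z(u)=0$ elsewhere.

\noindent
{\it Claim 2:} We have $A\tilde z=\lambda\tilde z$ on $G$.

All edges of $G$ which meet the support of $\tilde z$ belong to the first copy of $G^*$. At a vertex of $T_v$, the equation follows from the one for $\varphi_v$. At the vertex of a block $B$, we have $\tilde z=0$ and $A\tilde z=\sum_{v\in B}z(v)=0$, because all slots have value $1$. Every other vertex is neither in the support of $\tilde z$ nor adjacent to it. This proves Claim 2.

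The map $z\mapsto\tilde z$ is injective, so (iii) follows from Theorem \ref{hyper}(c).

It remains to obtain (iv). Write $Z=Z(\mathcal H)$, and let $b(v)$ be the total of $T_v$. By Lemma \ref{trees}, we can choose each $T_v$ independently and uniformly from two trees with different totals. There is a set of $\dim Z$ coordinates on which a member of $Z^\perp$ is determined by its other coordinates. So for each fixed $f\in\F_p^S$,
\[
\Pr\big(b+f\in Z^\perp\big)\leq2^{-\gamma|S|}.
\]
If $\delta=\delta(p,\gamma)>0$ is small enough, fewer than $2^{\gamma|S|}$ vectors $f$ have at most $\delta|S|$ nonzero entries. We can therefore fix the trees so that $b+f\notin Z^\perp$ for all such $f$.

Given $x:V(G)\rightarrow\F_p$, put
\[
f(v)=\sum_{u\in T_v}\varphi_v(u)\big(Lx(u)-1\big).
\]
Since $\lambda\equiv d$, we have $L\tilde z=0$ for all $z\in Z$. By the symmetry of $L$,
\[
\langle z,b+f\rangle=\langle\tilde z,Lx\rangle=\langle L\tilde z,x\rangle=0 .
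\]
So $f$ has more than $\delta|S|$ nonzero entries. The trees are disjoint, and hence $Lx(u)\neq1$ for more than $\delta|S|$ vertices $u$. Since $n=O_{p,d}(|S|)$, this gives (iv). Letting $g$ tend to infinity completes the proof of Theorem \ref{main2}. \qed

\section{Comparison with random regular graphs}\label{rand}

\subsection{An alternative for every graph sequence}

A distribution of $(X_0,\ldots,X_d)$ on $\F_p^{d+1}$ is called {\it harmonic} if $X_1+\cdots+X_d=dX_0$ with probability $1$. It is called {\it biased} if $X_0$ is neither constant nor uniformly distributed on $\F_p$.

\begin{lemma}\label{alt}
For every graph sequence $\bG$ and every prime $p$, at least one of the following holds.
\begin{description}
\item[(1)] $\St(\bG)$ contains a biased harmonic distribution.
\item[(2)] There are functions $x_j:V(G_j)\rightarrow\F_p$ with $Lx_j=1$ at all but $o(|V(G_j)|)$ vertices.
\end{description}
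\end{lemma}

\begin{proof}
Write $n=|V(G_j)|$. Suppose first that the kernel of $L$ has dimension $o(n)$. We solve the equations $Lx(v)=1$ for a maximal linearly independent set of rows of $L$. This gives (2).

Otherwise, along a subsequence, the kernel has dimension at least $2\epsilon n$ for some $\epsilon>0$. Let $K$ be the space of kernel vectors which vanish on a fixed set of $\lfloor\epsilon n\rfloor$ vertices. Then $\dim K\geq\epsilon n$. Choose $x\in K$ uniformly at random. Each coordinate of $x$ is either identically zero or uniform. So the expected proportion of zeros is at least $1/p+\epsilon/2-o(1)$.

There are at least $\epsilon n$ coordinates of $x$ which are independent and uniform. Hence, with probability $1-o(1)$, every value in $\F_p$ is taken at least $\epsilon n/(2p)$ times. It follows that for large $n$ some $x\in K$ has this property and also has at least $(1/p+\epsilon/3)n$ zeros. Any limit of the star distributions of these functions is harmonic and biased.
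\end{proof}

\subsection{The entropy inequality}

Let ${\rm H}$ denote Shannon entropy. We use the following inequality of Backhausz and Szegedy \cite{BSz}. For fixed $d$ and $p$, there are numbers $\epsilon_n\rightarrow0$ such that, with probability tending to $1$, every $\F_p$-valued coloring of a random $d$-regular graph on $n$ vertices satisfies
\begin{equation}\label{ent}
{\rm H}(X_0,\ldots,X_d)\geq\frac d2\,{\rm H}(X_0,X_1)-\epsilon_n .
\end{equation}

For the reader's convenience we recall the reason. In the configuration model, assign to every vertex its color and the colors to be found across its $d$ half-edges. There are $n^{O(1)}$ possible empirical distributions of these data. Each arises from at most $\exp(n{\rm H}(X_0,\ldots,X_d))$ assignments, since listing the neighbors in random order can only increase the entropy. By Stirling's formula, a random pairing is consistent with a given assignment with probability at most $n^{O(1)}\exp(-\frac{nd}2{\rm H}(X_0,X_1))$. A union bound gives (\ref{ent}) with $\epsilon_n=n^{-1/2}$. We may then condition on the graph being simple, as this event has probability bounded away from zero.

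\begin{lemma}\label{rigid}
Let $d\geq3$, and suppose that all $\F_p$-valued colorings of the graphs of $\bR$ satisfy (\ref{ent}). Then $\St(\bR)$ contains no biased harmonic distribution.
\end{lemma}

\begin{proof}
Consider a harmonic distribution in $\St(\bR)$, and put $h={\rm H}(X_0)$ and $h'={\rm H}(X_1\mid X_0)\leq h$. Since $X_d$ is determined by the other variables,
\[
\frac d2(h+h')\leq{\rm H}(X_0,\ldots,X_{d-1})\leq h+(d-1)h' .
\]
As $d>2$, this forces $h'=h$, and equality holds throughout. So $X_0,\ldots,X_{d-1}$ are independent. The variable $X_d=dX_0-X_1-\cdots-X_{d-1}$ has the same law as each of them. Therefore every nontrivial additive character $\psi$ of $\F_p$ satisfies
\[
|{\mathbb E}\,\psi(X_0)|\leq|{\mathbb E}\,\psi(X_0)|^{d-1}.
\]
Thus each of these absolute values is $0$ or $1$. If one of them is $1$, then $X_0$ is constant. If all of them are $0$, then $X_0$ is uniform.
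\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Take $p=3$ and $\lambda\equiv d$, and let $\bY$ be a sequence of graphs satisfying (i)--(iv) of Theorem \ref{main2}.

For each fixed $j$, a random $d$-regular graph has girth at least $j$ with probability bounded away from zero \cite{Bol}. With probability tending to $1$ it satisfies (\ref{ent}), and its nontrivial eigenvalues are at most $3\sqrt d$ in absolute value \cite{Friedman}. So we can choose graphs $R_j$ with all three properties. Let $\bR$ be the resulting sequence.

Now let $\bG$ be any $d$-regular sequence, and apply Lemma \ref{alt}. In case (1), Lemma \ref{rigid} shows that $\St(\bG)\not\subseteq\St(\bR)$. In case (2), $\St(\bG)$ contains a distribution for which
\[
dX_0-X_1-\cdots-X_d=1
\]
with probability $1$. By (iv), this distribution is not in $\St(\bY)$. This proves the first part of the theorem.

By Lemmas \ref{alt} and \ref{rigid}, alternative (2) holds for every sequence of graphs satisfying (\ref{ent}). Apply this to the sequence which contains, for each $n$, a graph satisfying (\ref{ent}) for which the least possible number of violations of $Lx={\mathbf 1}$ is largest. We see that this number is $o(n)$, uniformly over all such graphs. This proves the assertion about random regular graphs, and the assertion about $\bY$ is (iv). \qed

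\section{Concluding remarks}\label{remarks}

We close with several problems which our methods do not settle.

\noindent
(1) Both main theorems require $d$ to be large, since a vertex must be able to hold a whole block of $\mathcal H$. Do they remain true for all $d\geq3$? In particular, are there cubic graphs of large girth whose adjacency matrices have kernels of linear dimension over $\F_2$?

\noindent
(2) The constant $c$ in Theorem \ref{main2} is very small. Given $\epsilon>0$, is there a degree $d$ for which some $d$-regular graphs of arbitrarily large girth have rank at most $\epsilon n$ modulo $p$?

\noindent
(3) Our eigenvalue bound exceeds the Ramanujan bound by a factor $O(\log d)$. We do not know whether the graphs in Theorem \ref{main2} can be taken to be Ramanujan.

\noindent
(4) The colorings in Theorem \ref{main1} are distinguished by their distributions on stars. Discrepancy involves only the numbers of edges between color classes. Does the theorem hold for these coarser statistics? For example, can regular graphs of large girth have a smaller independence ratio than random regular graphs of the same degree?

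\end{document}
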